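\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\gG}{\mathscr{G}}
\newcommand{\hH}{\mathscr{H}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\dR}{\mathbf{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bl}{Bl}

\title[Undecidability of derived equivalence]{Undecidability of derived equivalence via flops of Quot schemes}
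\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether two smooth projective varieties defined over $\bQ$ are derived equivalent, or whether the derived category of one is a semiorthogonal summand of that of the other. The first statement holds already for rational varieties with tilting bundles, so derived equivalence of finite dimensional algebras is undecidable as well. The equivalences come from the Quot formula, applied to flops of Wehler hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The derived equivalence problem}
Let $Y$ and $Y'$ be smooth projective varieties over $\bC$. We write $Y\le_K Y'$ if there are birational morphisms $Y\leftarrow Z\to Y'$ from a smooth projective variety such that $K_{Z/Y}-K_{Z/Y'}$ is effective. We call $Y$ and $Y'$ \textit{K-equivalent} if this divisor can be taken to be zero. Bondal--Orlov~\cite{BO} and Kawamata~\cite{Kaw} proposed these conditions as the geometric counterparts of the relations
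\begin{align}\label{relations}
D^b(Y')=\langle \mathcal{B}, D^b(Y)\rangle, \qquad D^b(Y')\simeq D^b(Y).
\end{align}
Many instances of (\ref{relations}) are known. A large class is given by the Quot formula, which was conjectured by Jiang~\cite{Jia1}, proved by Toda~\cite{Tod}, and extended in~\cite{Jia2}. On the other hand, Zhang--Zhang~\cite{ZZ} recently showed that $Y\le_K Y'$ does not always imply the first relation.

Behind these works lies the question whether some criterion tells, from the two varieties, when the relations (\ref{relations}) hold. Our main result says that no such criterion can be computable.

\begin{thm}\label{intro:equiv}
Let $m\ge 135$ and $n=65$. There are a smooth projective family $\{Y_{\gamma}\}$ of $m$-dimensional varieties over $\PGL_n$, defined over $\bQ$, and a subgroup $\Gamma\subset \PGL_n(\bQ)$ with the following properties.
\begin{enumerate}
\item The varieties $Y_{\gamma}$ for $\gamma\in\PGL_n(\bC)$ are pairwise non-isomorphic. They are rational and have full exceptional collections.
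\item For $\gamma,\gamma'\in\PGL_n(\bC)$ we have
\begin{align*}
D^b(Y_{\gamma})\simeq D^b(Y_{\gamma'})
\iff Y_{\gamma},\ Y_{\gamma'} \mbox{ are K-equivalent}
\iff \gamma'\in \Gamma\gamma.
\end{align*}
\item No algorithm decides whether a given element of $\PGL_n(\bQ)$ lies in $\Gamma$.
\end{enumerate}
\end{thm}

A second family treats semiorthogonal decompositions.

\begin{thm}\label{intro:sod}
Let $n\ge 65$. There are a smooth projective family $\{Y_{\gamma}\}$ over $\PGL_n$, defined over $\bQ$, of mutually birational $n$-folds of Kodaira dimension one, and a subgroup $\Gamma\subset\PGL_n(\bQ)$ with undecidable membership, such that the following are equivalent:
\begin{enumerate}
\item there is a fully faithful functor $D^b(Y_{\gamma})\to D^b(Y_{\gamma'})$;
\item $D^b(Y_{\gamma})\simeq D^b(Y_{\gamma'})$;
\item $Y_{\gamma}\le_K Y_{\gamma'}$;
\item $\gamma'\in\Gamma\gamma$.
\end{enumerate}
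\end{thm}

A smooth projective variety has at most countably many Fourier--Mukai partners~\cite{AT}. Kawamata conjectured that there are finitely many, and Lesieutre~\cite{Les1} disproved this with blow-ups of $\bP^3$ at eight points which are related by flops. That is the earlier work closest to ours. Theorem~\ref{intro:equiv} shows that the partners of one fixed variety, inside one algebraic family, can form a non-computable set.

There are two related undecidability results. Poonen~\cite{Poo} proved that one cannot decide whether some automorphism of a variety moves a given point into a given subvariety. Manolescu--Rozenblyum~\cite{MR} treat equivalence problems for noncommutative semifree dg algebras, which are not required to be proper.

\begin{rmk}
We do not settle whether flops induce derived equivalences in general. In the above families the predicted link with K-equivalence does hold, and both sides of it are undecidable. We make no claim about the isomorphism problem for projective varieties, which is trivial in our families. The bounds $135$ and $65$ come from the size of a group presentation, and we do not know what happens in small dimensions.
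\end{rmk}

The proof starts from a hypersurface $X\subset(\bP^1)^n\times\bP^N$ of degree two in each factor $\bP^1$. It has $n$ birational involutions, studied in the Calabi--Yau case by Cantat--Oguiso~\cite{CO}. At a singular point of a fiber of $X\to\bP^N$ they act by reflections with respect to the Hessian, which we can prescribe freely. We blow up such points, and then finite sets of tangent directions. By the Quot formula, sets in the same orbit give derived equivalent varieties, and we prove the converse. Finally, two suitable Hessians turn the orbit problem into the word problem of any given finitely presented group. The use of blow-ups to cut a group down to a stabilizer is borrowed from~\cite{Les2, DO}, and the last step is modeled on Mihailova's fiber products~\cite{Mih}.

\subsection{Applications}
Since $\PGL_n$ is affine, equations for $Y_{\gamma}$ are obtained by substituting $\gamma$ into a fixed system of equations. Hence we have the following:

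\begin{cor}\label{cor:alg}
No algorithm takes equations over $\bQ$ for smooth projective varieties $Y$, $Y'$ and decides whether they are derived equivalent. The same holds for the existence of a fully faithful functor $D^b(Y)\to D^b(Y')$, for K-equivalence, and for the relation $Y\le_K Y'$. In each case $Y$ may be fixed, and $Y'$ may be assumed birational to $Y$.
\end{cor}

The varieties in Theorem~\ref{intro:equiv} have tilting bundles. This gives a result in representation theory, proved in Subsection~\ref{subsec:tilt}.

\begin{cor}\label{cor:findim}
No algorithm takes the structure constants of two finite dimensional $\bQ$-algebras $A$, $A'$ and decides whether $A\otimes\bC$ and $A'\otimes\bC$ are derived equivalent. This remains true for a fixed $A$ and for algebras of finite global dimension.
\end{cor}

There is also the usual consequence for provability, see Subsection~\ref{subsec:final}.

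\begin{cor}\label{cor:zfc}
If ZFC is consistent, there are two smooth projective rational varieties defined over $\bQ$ which are not derived equivalent, but for which this cannot be proved in ZFC.
\end{cor}

\subsection{Notation and convention}
Varieties defined over $\bQ$ are regarded as complex varieties, and functors are exact and $\bC$-linear. We write $D^b(Y)$ for the bounded derived category of coherent sheaves. For a coherent sheaf $\gG$ on $T$, the scheme $\Quot_{T,1}(\gG)$ parametrizes its locally free quotients of rank one. A \textit{pseudo-automorphism} is a birational self-map which is an isomorphism in codimension one.

By Orlov's theorem, a fully faithful functor $\Phi\colon D^b(Y)\to D^b(Y')$ between smooth projective varieties has a Fourier--Mukai kernel $\kK\in D^b(Y\times Y')$. The fiber of $\Supp\kK$ over $x\in Y$ is $\Supp\Phi(\oO_x)$. We refer to~\cite{Huy} for these facts. The projections to $Y$ and $Y'$, from $Y\times Y'$ or from any variety mapping to it, are denoted by $p$ and $q$.

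\section{Proofs of Theorems~\ref{intro:equiv} and~\ref{intro:sod}}
\subsection{Wehler hypersurfaces with common fixed points}\label{subsec:wehler}
Let $n\ge4$, and let $B_1,\ldots,B_5$ be symmetric $n\times n$ matrices over $\bQ$ whose diagonal entries are $1$. We set $Q_k(v)={}^tvB_kv$.

We fix five points $x^{(1)},\ldots,x^{(5)}\in\bQ^n\subset(\bP^1)^n$ which differ in every coordinate, and such that no non-trivial automorphism of $(\bP^1)^n$ preserves this set of points. A general choice works, because a general set of five points in $\bP^1$ has trivial stabilizer in $\PGL_2$, and two general such sets are not projectively equivalent.

Let $M=(\bP^1)^n\times\bP^N$, with affine coordinates $x_1,\ldots,x_n$ on the first $n$ factors and a point $t$ of the last one. Let $H_1,\ldots,H_n$ and $H_0$ be the corresponding hyperplane classes, and let $M_i$ be the product with the $i$-th $\bP^1$ omitted. We consider a hypersurface
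\begin{align*}
X=\{F=0\}\in|2H_1+\cdots+2H_n+dH_0|, \qquad m:=\dim X=n+N-1,
\end{align*}
defined over $\bQ$. For $1\le i\le n$ we write
\begin{align*}
F=a_ix_i^2+b_ix_i+c_i,
\end{align*}
where $a_i,b_i,c_i$ are sections of the line bundle $L_i$ of multidegree $(2,\ldots,2,d)$ on $M_i$. We impose three conditions:
\begin{enumerate}
\item[(a)] $X$ is smooth.
\item[(b)] For each $i$, the locus $\{a_i=b_i=c_i=0\}\subset M_i$ has codimension three.
\item[(c)] There are points $P_k=(x^{(k)},t^{(k)})\in X(\bQ)$ and constants $\lambda_k\ne0$, for $1\le k\le5$, such that
\begin{align*}
F(x^{(k)}+v,t^{(k)})=\lambda_kQ_k(v)+(\mbox{terms of degree}\ge3\mbox{ in }v).
\end{align*}
\end{enumerate}
We set $P=\{P_1,\ldots,P_5\}$.

\begin{lem}\label{lem:exist}
Such an $X$ exists in each of the following cases.
\begin{enumerate}
\item[(I)] $d=1$ and $N\ge n+6$. Here we can take $X$ to be the projectivization of a vector bundle on $(\bP^1)^n$.
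\item[(II)] $d=5$ and $N=1$.
\end{enumerate}
\end{lem}
\begin{proof}
(I) Take $F=\sum_{j=0}^Nt_jF_j(x)$, where $F_k=Q_k(x-x^{(k)})$ for $1\le k\le5$, and the other $F_j$ are general forms of multidegree $(2,\ldots,2)$. There are at least $n+2$ of the latter. Now $n+2$ general sections of a globally generated bundle of rank three on $(\bP^1)^{n-1}$ generate it. So the $F_j$ span $H^0(\bP^1,\oO(2))$ on every fiber of every projection $(\bP^1)^n\to(\bP^1)^{n-1}$. Hence $X$ is a $\bP^{N-1}$-bundle over $(\bP^1)^n$, and the locus in (b) is a $\bP^{N-3}$-bundle over $(\bP^1)^{n-1}$. For (c), let $t^{(k)}$ be the $k$-th coordinate point.

(II) Let $t^{(k)}=k\in\mathbb{A}^1$. Let $V$ be the vector space of those $F$ which have an expansion as in (c), with $\lambda_k=0$ allowed. It contains $G(x)\prod_k(t-k)$ for every form $G$ of multidegree $(2,\ldots,2)$. By interpolation in $t$, its restriction to the fiber $t=k$ is spanned by $Q_k(v)$ and the monomials in $v=x-x^{(k)}$ of total degree at least three.

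Consider a point of this fiber, and let $I$ be the set of $j$ such that $v_j\ne0$ in $\bP^1$. If $|I|\ge2$, the section $\prod_{j\in I}v_j^2$ does not vanish at the point. If $|I|=1$, the section $Q_k$ does not vanish there. So the base locus of $V$ is $P$. The member $\prod_k(t-k)$ is smooth at $P$. By Bertini's theorem, a general member satisfies (a) and (c).

In the same way, $V$ surjects onto the sections of $\oO(2)$ on a fiber of $M\to M_i$, unless $t=k$ for some $k$ and at most one $v_j$ with $j\ne i$ is non-zero. These exceptions form a union of curves in $M_i$, of codimension $n-1\ge3$. So a general member satisfies (b). As $V$ is defined over $\bQ$, we may take $F$ over $\bQ$.
\end{proof}

From now on, $X$ is as in (I) or (II). In both cases
\begin{align}\label{canonical}
K_X=(d-N-1)H_0\ne0, \qquad K_X^{m-1}=0.
\end{align}
The projection $X\to M_i$ has degree two, with covering involution
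\begin{align*}
\sigma_i\colon x_i\mapsto -x_i-\frac{b_i}{a_i}=x_i-\frac{1}{a_i}\frac{\partial F}{\partial x_i}.
\end{align*}
By (b) the projection is finite outside a subset of codimension two in $X$, so $\sigma_i$ is a pseudo-automorphism. We obtain an action of the free product
\begin{align*}
W=\langle\sigma_1,\ldots,\sigma_n\mid\sigma_1^2=\cdots=\sigma_n^2=1\rangle
\end{align*}
on $X$ by pseudo-automorphisms over $\bP^N$.

By (c) we have $a_i(P_k)\neq0$ and $\partial F/\partial x_i(P_k)=0$. Therefore every element of $W$ is an isomorphism near $P_k$ and fixes $P_k$. The tangent space $T_{P_k}X$ contains the tangent space $\bC^n$ of $(\bP^1)^n\times\{t^{(k)}\}$, and $\sigma_i$ acts on it by the reflection
\begin{align}\label{reflection}
v\mapsto v-2(B_kv)_i\,e_i,
\end{align}
where $e_1,\ldots,e_n$ is the standard basis. Let
\begin{align*}
\rho_k\colon W\to\PGL_n(\bQ)
\end{align*}
be the resulting homomorphism. It depends only on $B_k$.

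Let $\Pi_k\cong\bP^{n-1}$ be the space of lines in this $\bC^n$. It lies in the exceptional divisor of $\Bl_PX$ over $P_k$. The group $W$ acts on $\Pi=\bigsqcup_k\Pi_k$ through the $\rho_k$. For a finite subset $S\subset\Pi$, we define
\begin{align*}
Y_S:=\Bl_S\Bl_PX.
\end{align*}

\subsection{Flops as Quot schemes}
We use the Quot formula for quotients of rank one of a sheaf of rank zero. This case goes back to Jiang--Leung~\cite{JL}.

\begin{thm}\emph{(\cite[Corollary~1.2]{Tod})}\label{thm:quot}
Let $T$ be a smooth quasi-projective variety, $\gG$ a coherent sheaf on $T$ of rank zero and homological dimension at most one, and $\hH=\mathcal{E}xt^1(\gG,\oO_T)$. If $\Quot_{T,1}(\gG)$ and $\Quot_{T,1}(\hH)$ have dimension $\dim T-1$, then they are derived equivalent.
\end{thm}

\begin{prop}\label{prop:flop}
For $w\in W$, the varieties $Y_S$ and $Y_{wS}$ are K-equivalent and derived equivalent.
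\end{prop}
\begin{proof}
The map $w$ lifts to a birational map $Y_S\dashrightarrow Y_{wS}$ over $\bP^N$, which is an isomorphism near the exceptional loci over $X$. Since $K_X$ is pulled back from $\bP^N$, this is a K-equivalence.

For the second claim we may assume $w=\sigma_i$, and we drop the index $i$ from $a_i,b_i,c_i,L_i$. Let $T$ be the total space of $L$, with tautological section $\zeta$. Let $\gG$ be the cokernel of
\begin{align*}
\phi=\begin{pmatrix}a&b-\zeta\\ \zeta&c\end{pmatrix}\colon (L^{-1})^{\oplus2}\to\oO_T^{\oplus2}.
\end{align*}
It is a sheaf on the divisor $Z=\{\det\phi=0\}$. Writing $x_i=u/v$, the scheme $\Quot_{T,1}(\gG)\subset T\times\bP^1$ is given by
\begin{align*}
au+\zeta v=0, \qquad (b-\zeta)u+cv=0.
\end{align*}
Eliminating $\zeta$ on the charts $v\ne0$ and $u\ne0$ identifies it with $X$. Let $f\colon X\to Z$ be the structure morphism. The transpose of $\phi$ is $\iota^{\ast}\phi$, where $\iota$ is the involution $\zeta\mapsto b-\zeta$ of $T$. So $\Quot_{T,1}(\hH)$ is again $X$, with structure morphism $\iota\circ f$. As $\zeta=-ax_i$ on $X$, we have $\iota\circ f=f\circ\sigma_i$ as rational maps.

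Near $f(P)$ the entry $a$ is invertible. There $f$ and $\iota\circ f$ are isomorphisms, $Z$ is smooth, and $\gG$ is a line bundle on $Z$. Let $\widetilde{T}$ be obtained by blowing up $T$ at $f(P)$, and then at the points of the strict transform of $Z$ which correspond to $S$ under $f$. Let $\widetilde{Z}\subset\widetilde{T}$ be the strict transform of $Z$. Let $\widetilde{\gG}$ be the pull-back of $\gG$ to $\widetilde{Z}$, regarded as a sheaf on $\widetilde{T}$, and put $\widetilde{\hH}=\mathcal{E}xt^1(\widetilde{\gG},\oO_{\widetilde{T}})$.

Near the exceptional locus, both sheaves are line bundles on the Cartier divisor $\widetilde{Z}$. Away from it they agree with $\gG$ and $\hH$. Hence $\widetilde{\gG}$ has homological dimension one, and
\begin{align*}
\Quot_{\widetilde{T},1}(\widetilde{\gG})=X\times_{f,Z}\widetilde{Z}=Y_S,\qquad
\Quot_{\widetilde{T},1}(\widetilde{\hH})=X\times_{\iota f,Z}\widetilde{Z}=Y_{\sigma_iS}.
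\end{align*}
Both have dimension $m=\dim\widetilde{T}-1$, so Theorem~\ref{thm:quot} applies.
\end{proof}

\subsection{Pseudo-automorphisms}
The next lemma follows the method of~\cite{CO}.

\begin{lem}\label{lem:psaut}
\emph{(i)} Every pseudo-automorphism of $X$ has the form $\alpha\circ w$ with $\alpha\in\Aut(X)$ and $w\in W$.

\emph{(ii)} If $\alpha\in\Aut(X)$ preserves $P$, then it fixes $P$ and $\Pi$ pointwise.
\end{lem}
\begin{proof}
(i) By the Lefschetz theorem, $\Pic(X)$ is free with basis $H_0,\ldots,H_n$. Pseudo-automorphisms act on it, preserve effective classes, and fix $H_0$ by (\ref{canonical}). We have $\sigma_i^{\ast}H_j=H_j$ for $j\ne i$. The divisor $\{x_i=\infty\}\subset X$ maps isomorphically onto $\{a_i=0\}\subset M_i$, so (b) gives
\begin{align*}
H_i+\sigma_i^{\ast}H_i=L_i.
\end{align*}
For $D=\sum_{i=0}^nm_iH_i$ we set $\nu(D)=m_1+\cdots+m_n$. Then
\begin{align*}
D\cdot H_0^N\cdot(H_1+\cdots+H_n)^{n-2}&=2(n-1)!\,\nu(D),\\
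\nu(\sigma_i^{\ast}D)&=\nu(D)+2(n-2)m_i.
\end{align*}
The first formula shows that $\nu\ge0$ on effective classes.

Let $g$ be a pseudo-automorphism and let $H$ be very ample. Choose $w\in W$ which minimizes $\nu((gw)^{\ast}H)$. By the second formula, the coefficients of $H_1,\ldots,H_n$ in $(gw)^{\ast}H$ are non-negative. Hence $(gw)^{\ast}(H+lH_0)$ is base point free for $l\gg0$, and $gw$ is a morphism. It is birational, contracts no divisor, and has smooth target, so it is an isomorphism.

(ii) The locus in (b) is non-empty, as an intersection of three ample divisors. So $X$ contains a fiber $\ell_i$ of $M\to M_i$, and $H_j\cdot\ell_i=\delta_{ij}$ for $0\le j\le n$. It follows that $\sum m_iH_i$ is non-negative on all curves of $H_0$-degree zero if and only if $m_1,\ldots,m_n\ge0$.

Since $\alpha^{\ast}$ preserves this cone, we have $\alpha^{\ast}H_i=H_{\tau(i)}+l_iH_0$ for a permutation $\tau$ of $\{1,\ldots,n\}$. The square of this class is zero and $H^4(M,\bQ)\to H^4(X,\bQ)$ is injective, so $l_i=0$. By the K\"unneth formula, $H^0(M,H_j)=H^0(X,H_j)$ for all $j$. Therefore $\alpha$ is the restriction of some
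\begin{align*}
(\alpha_1,\alpha_2)\in\Aut((\bP^1)^n)\times\Aut(\bP^N).
\end{align*}
If $\alpha$ preserves $P$, then $\alpha_1=\mathrm{id}$ by the choice of the $x^{(k)}$. So $\alpha$ fixes $P_k$, and $(\alpha_1,\alpha_2)$ is the identity on $(\bP^1)^n\times\{t^{(k)}\}$.
\end{proof}

Below we write $Y=Y_S$ and $Y'=Y_{S'}$, with blow-down maps $\pi\colon Y\to X$ and $\pi'\colon Y'\to X$.

\begin{lem}\label{lem:mark}
Let $g$ be a pseudo-automorphism of $X$ such that the induced map $Y\dashrightarrow Y'$ contracts no divisor. Then $wS\subset S'$ for some $w\in W$.
\end{lem}
\begin{proof}
Write $g=\alpha\circ w$. It is an isomorphism near $P_k$, so it carries the exceptional divisor of the blow-up at $P_k$ to that of the blow-up at $\alpha(P_k)$. The latter must appear on $Y'$, so $\alpha(P_k)\in P$. By Lemma~\ref{lem:psaut}~(ii), $g$ acts on $\Pi$ as $w$ does. For $s\in S$, it carries the exceptional divisor over $s$ to that of the blow-up of $\Bl_PX$ at $ws$. This divisor appears on $Y'$ only if $ws\in S'$.
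\end{proof}

\subsection{Derived equivalences}
We begin with a standard observation.

\begin{lem}\label{lem:graph}
Let $\Phi\colon D^b(Y)\to D^b(Y')$ be fully faithful with kernel $\kK$. Suppose that $\Phi(\oO_x)$ has finite support for general $x$. Then exactly one component of $\Supp\kK$ dominates $Y$, and it is the closure of the graph of a birational map.
\end{lem}
\begin{proof}
The support of $\Phi(\oO_x)$ is non-empty and connected, since its endomorphism ring is $\bC$. So for general $x$ it is a single point $g(x)$, and $g$ is a rational map. Two non-zero complexes supported at the same closed point have a non-zero morphism in some degree. Hence $g$ is generically injective. As $\dim Y=\dim Y'$, it is birational.
\end{proof}

Let $E_1,\ldots,E_r$ be the total transforms on $Y$ of the exceptional divisors of the $r=5+|S|$ point blow-ups. They satisfy $E_j\cdot E_{j'}=0$ for $j\ne j'$, $E_j\cdot\pi^{\ast}\Pic(X)=0$ and $E_j^m=(-1)^{m-1}$. Since $K_Y=\pi^{\ast}K_X+(m-1)\sum_jE_j$, the formula (\ref{canonical}) gives
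\begin{align}\label{powers}
K_Y^{m-1}=(m-1)^{m-1}\sum_jE_j^{m-1},\qquad K_Y^m\ne0.
\end{align}
The same holds for $Y'$.

\begin{prop}\label{prop:equiv}
The following are equivalent:
\begin{enumerate}
\item $D^b(Y_S)\simeq D^b(Y_{S'})$;
\item $Y_S$ and $Y_{S'}$ are K-equivalent;
\item $wS=S'$ for some $w\in W$.
\end{enumerate}
Moreover $Y_S\cong Y_{S'}$ only if $S=S'$.
\end{prop}
\begin{proof}
Proposition~\ref{prop:flop} gives (3)$\Rightarrow$(1).

For (1)$\Rightarrow$(2) we use a variant of an argument in~\cite{Kaw}. Let $\kK$ be the kernel of an equivalence, and let $C$ be a resolution of a component of $\Supp\kK$ which dominates $Y$. Equivalences commute with Serre functors, which implies that $p^{\ast}K_Y$ and $q^{\ast}K_{Y'}$ are numerically equivalent on $C$, see~\cite[Section~6.1]{Huy}. Put $e=\dim C-m$, and let $A$ be ample on $Y'$. The general fiber of $p$ maps generically finitely to $Y'$, so by (\ref{powers})
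\begin{align*}
0\ne(p^{\ast}K_Y)^m\cdot(q^{\ast}A)^e=(q^{\ast}K_{Y'})^m\cdot(q^{\ast}A)^e.
\end{align*}
This forces $e=0$. By Lemma~\ref{lem:graph}, both $p$ and $q$ are birational on $C$. The divisor $K_{C/Y}-K_{C/Y'}$ is numerically trivial, so it is zero by the negativity lemma~\cite[Lemma~3.39]{KM} applied to $p$ and to $q$.

For (2)$\Rightarrow$(3), let $p\colon C\to Y$ and $q\colon C\to Y'$ give a K-equivalence. Then $g=qp^{-1}$ is an isomorphism in codimension one. Let $H\subset X$ be a general very ample divisor. The divisor $H_C=(\pi'q)^{\ast}H$ is irreducible, and $D=p(H_C)$ is the strict transform of $\pi(D)$. We write
\begin{align*}
D=\pi^{\ast}\pi(D)-\sum_j\mu_jE_j,
\end{align*}
where the $\mu_j\ge0$ are the multiplicities at the centers. By (\ref{powers}) for $Y$ and $Y'$, we have
\begin{align*}
(-1)^m(m-1)^{m-1}\sum_j\mu_j=K_Y^{m-1}\cdot D=K_{Y'}^{m-1}\cdot\pi'^{\ast}H=0.
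\end{align*}
So $\pi(D)$ avoids $P$. Then $H_C$ is disjoint from the strict transform of each $\pi$-exceptional divisor, so $\pi'g$ contracts each such divisor to a point. By symmetry, $g$ matches the $\pi$-exceptional divisors with the $\pi'$-exceptional ones. Thus $g$ induces a pseudo-automorphism of $X$, and $|S|=|S'|$. Now Lemma~\ref{lem:mark} gives (3).

If $g$ is an isomorphism, it maps $\pi^{-1}(P)$ onto $\pi'^{-1}(P)$ by the above. So it descends to an automorphism of $X$ preserving $P$, and $S=S'$ by Lemma~\ref{lem:psaut}~(ii).
\end{proof}

\subsection{Semiorthogonal decompositions}
In this subsection $X$ is as in (II). So $m=n$, and $K_X=3H_0$ is base point free. A fully faithful functor need not commute with Serre functors, and we work with sections of the canonical bundle instead. We need the following result of Kawatani--Okawa.

\begin{thm}\emph{(\cite[Theorem~3.1]{KO})}\label{thm:KO}
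Let $Z$ be a smooth projective variety with a semiorthogonal decomposition $D^b(Z)=\langle\mathcal{B},\mathcal{A}\rangle$. Then either all objects of $\mathcal{A}$, or all objects of $\mathcal{B}$, are supported in the base locus of $|K_Z|$.
\end{thm}

\begin{prop}\label{prop:ff}
In case \emph{(II)}, the following are equivalent:
\begin{enumerate}
\item there is a fully faithful functor $\Phi\colon D^b(Y_S)\to D^b(Y_{S'})$;
\item $Y_S\le_KY_{S'}$;
\item $wS\subset S'$ for some $w\in W$.
\end{enumerate}
\end{prop}
\begin{proof}
If (3) holds, then $Y_{S'}$ is a blow-up of $Y_{wS}$. So (1) follows from Proposition~\ref{prop:flop} and Orlov's blow-up formula~\cite{Orl}.

Suppose that (2) holds, with birational morphisms $p$, $q$ from a common resolution. Every $q$-exceptional divisor is then $p$-exceptional, so $qp^{-1}$ contracts no divisor. Since $K_X$ is nef, every birational self-map of $X$ is a pseudo-automorphism~\cite[Corollary~3.54]{KM}. Thus Lemma~\ref{lem:mark} gives (3).

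It remains to prove (1)$\Rightarrow$(2). Let $\kK$ be the kernel of $\Phi$. The base loci of $|K_Y|$ and $|K_{Y'}|$ are $D=\pi^{-1}(P)$ and $D'=\pi'^{-1}(P)$. We set $U=Y'\setminus D'\cong X\setminus P$.

\textit{Step 1. Some component $C_0$ of $\Supp\kK$ dominates both $Y$ and $Y'$.}

The action of $\Phi$ on cohomology is injective, as the adjoint gives a left inverse. It maps $H^{n,0}(Y)\neq0$ into $H^{n,0}(Y')$, see~\cite[Section~5.2]{Huy}. So there are holomorphic $n$-forms $\eta$ on $Y$ and $\eta'$ on $Y'$ with
\begin{align*}
\int_{Y\times Y'}\mathrm{ch}(\kK)\sqrt{\mathrm{td}_{Y\times Y'}}\cdot p^{\ast}\eta\cdot q^{\ast}\overline{\eta'}\ne0.
\end{align*}
The class $\mathrm{ch}(\kK)\sqrt{\mathrm{td}_{Y\times Y'}}$ is a rational combination of classes of subvarieties of $\Supp\kK$. The form $p^{\ast}\eta\wedge q^{\ast}\overline{\eta'}$ vanishes on any subvariety which does not dominate both factors. This proves the claim.

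\textit{Step 2. There is a morphism}
\begin{align*}
\theta\colon\kK^{\vee}\otimes p^{\ast}\omega_Y\to\kK^{\vee}\otimes q^{\ast}\omega_{Y'}
\end{align*}
\textit{which is an isomorphism on $Y\times U$.}

Let $\mathcal{A}$ be the essential image of $\Phi$, so that $D^b(Y')=\langle\mathcal{A}^{\perp},\mathcal{A}\rangle$. By Step 1, some $\Phi(\oO_x)$ is not supported in $D'$. By Theorem~\ref{thm:KO}, all objects of $\mathcal{A}^{\perp}$ are supported in $D'$. Hence $\oO_y\in\mathcal{A}$ for $y\in U$.

Up to the shift $[n]$, the source and target of $\theta$ are the kernels of the right and left adjoints $\Phi^R$ and $\Phi^L$. The units of the two adjunctions give a natural transformation
\begin{align*}
\Phi^R\to\Phi^R\Phi\Phi^L\cong\Phi^L,
\end{align*}
which is an isomorphism on $\mathcal{A}$. The units are induced by morphisms of kernels~\cite{CW}, so this defines $\theta$. Its derived restriction to $Y\times\{y\}$ is an isomorphism for each $y\in U$, as required.

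\textit{Step 3. $\Supp\kK$ is disjoint from $D\times U$.}

Let $\mathcal{L}=\kK^{\vee}|_{Y\times U}$. Its fiber over $y\in U$ is a shift of $\Phi^L(\oO_y)$. Since $\oO_y\in\mathcal{A}$, this fiber has only scalar endomorphisms and no self-extensions of negative degree. By cohomology and base change, the cone of $\oO_U\to\dR q_{\ast}\dR\mathcal{H}om(\mathcal{L},\mathcal{L})$ lies in degrees $\ge1$. Therefore
\begin{align*}
\Hom(\mathcal{L},\mathcal{L}\otimes q^{\ast}\omega_U)=H^0(U,\omega_U)=H^0(X,\omega_X).
\end{align*}
We obtain a linear map $\tau\colon H^0(Y,\omega_Y)\to H^0(X,\omega_X)$ such that $\theta\circ p^{\ast}s=q^{\ast}\tau(s)$ on $\mathcal{L}$. As $\theta$ is invertible on $Y\times U$, Nakayama's lemma shows that $p^{\ast}s$ and $q^{\ast}\tau(s)$ have the same zeros on $\Supp\mathcal{L}$.

By Step 1, $p(\Supp\mathcal{L})$ is dense in $Y$, so $\tau$ is injective. It is bijective since both spaces have the same dimension. Given $(x,y)\in\Supp\mathcal{L}$, we can thus find $s$ with $\tau(s)(y)\ne0$. Then $s(x)\ne0$, so $x\notin D$.

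\textit{Step 4. $C_0$ is the closure of the graph of a birational map.}

By Step 3, the image of $\Supp\kK$ in $X\times X$ has a finite fiber over the point $P_1$ of the first factor. By semicontinuity, $\pi'(\Supp\Phi(\oO_x))$ is finite for general $x$. The set $\Supp\Phi(\oO_x)$ is connected, and for general $x$ it meets $U$ by Step 1. So it is a point, and Lemma~\ref{lem:graph} applies.

\textit{Step 5. The K-inequality.}

Let $C$ be a resolution of $C_0$, and put $\Delta=K_{C/Y}-K_{C/Y'}$. Take a cohomology sheaf of $\kK^{\vee}$ whose support contains $C_0$. Let $\mathcal{F}$ be its pull-back to $C$ modulo torsion, of rank $l>0$. By Step 2, $\theta$ induces a generically bijective map
\begin{align*}
\mathcal{F}\otimes p^{\ast}\omega_Y\to\mathcal{F}\otimes q^{\ast}\omega_{Y'}.
\end{align*}
Its determinant gives a non-zero rational function $\varphi$ with $\mathrm{div}(\varphi)+l\Delta\ge0$. The birational self-map of $X$ defined by $C$ is a pseudo-automorphism, so every component of $\Delta$ is exceptional for $\pi p\colon C\to X$. Hence $\varphi$ has no poles on $X$ and is constant. Therefore $\Delta\ge0$.
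\end{proof}

\subsection{Reflection groups and the word problem}
We now choose the matrices $B_1$ and $B_2$.

\begin{prop}\label{prop:word}
Let $G=\langle g_1,g_2\mid r_1,\ldots,r_l\rangle$ be a finitely presented group, and let $n\ge5+5l$. There are symmetric integer $n\times n$ matrices $B_1$, $B_2$ with diagonal entries $1$, and a computable map $u\mapsto\widehat{u}$ from words in $g_1,g_2$ to $W$, such that
\begin{align*}
u=1\mbox{ in }G\iff\rho_2(\widehat{u})\in\rho_2(\ker\rho_1).
\end{align*}
\end{prop}
\begin{proof}
Let $\Lambda\subset W$ be the subgroup generated by $\sigma_1,\ldots,\sigma_5$. We regard words in $g_1,g_2$ as elements of $\Lambda$ by setting $g_1=\sigma_1\sigma_2$ and $g_2=\sigma_3\sigma_4$. We rename $5l$ of the generators $\sigma_6,\ldots,\sigma_n$ as $\sigma_{ij}$, for $1\le i\le5$ and $1\le j\le l$. Define retractions $\psi_1,\psi_2\colon W\to\Lambda$ by
\begin{align*}
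\psi_1(\sigma_{ij})=\sigma_i,\qquad\psi_2(\sigma_{ij})=r_j\sigma_ir_j^{-1},
\end{align*}
and by sending any remaining generators to $\sigma_1$. Let $N_k=\ker\psi_k$.

The Coxeter group $\Lambda$ acts faithfully on $\bQ^5$ by its geometric representation~\cite[Section~5.4]{Hum}. Here $\sigma_i$ is the reflection in the $i$-th basis vector, for the bilinear form with diagonal entries $1$ and all other entries $-1$. Since $\Lambda$ has trivial center, only the identity acts by a scalar.

Fix $k\in\{1,2\}$. For $1\le i\le n$, the element $\psi_k(\sigma_i)$ is the reflection in an integer vector $\beta_i$ with $(\beta_i,\beta_i)=1$. We define $B_k$ to be the Gram matrix of $\beta_1,\ldots,\beta_n$. The surjection $\bQ^n\to\bQ^5$, $e_i\mapsto\beta_i$, intertwines the action (\ref{reflection}) with $\psi_k$, and $W$ fixes its kernel pointwise. So $N_k$ acts trivially on the kernel and on the quotient, hence through an abelian group on $\bQ^n$. We conclude that
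\begin{align}\label{sandwich}
[N_k,N_k]\subset\ker\rho_k\subset N_k.
\end{align}

For a word $u$, we set
\begin{align*}
c_1=u\sigma_5u^{-1}\sigma_5,\qquad c_2=\sigma_1c_1\sigma_1,\qquad\widehat{u}=[[c_1,c_2],c_1].
\end{align*}
Let $J=\ker\rho_1\cdot\ker\rho_2$. We have to show that $u=1$ in $G$ if and only if $\widehat{u}\in J$.

Suppose that $u=1$ in $G$. The group $W/N_1N_2$ is generated by $\sigma_1,\ldots,\sigma_5$, and in it we have $\sigma_i=\sigma_{ij}=r_j\sigma_ir_j^{-1}$. So each $r_j$ is central there, and hence so is $u$. Thus $c_1,c_2\in N_1N_2$. By (\ref{sandwich}), the images of $N_1$ and $N_2$ in $W/J$ are abelian normal subgroups. The commutator subgroup of their product lies in their intersection, which is central in the product. Hence $\widehat{u}\in J$.

Suppose that $u\ne1$ in $G$. Let
\begin{align*}
G'=\langle\sigma_1,\ldots,\sigma_4\mid\sigma_1^2,\ldots,\sigma_4^2,\ r_1,\ldots,r_l\rangle.
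\end{align*}
This group is obtained from $G$ by amalgamating the dihedral groups $\langle g_i\rangle\rtimes\bZ/2$ along $\langle g_i\rangle$, for $i=1$ and then for $i=2$. So $G$ embeds in $G'$. The relators have even length, so the elements $1,u,\sigma_1,\sigma_1u$ of $G'$ are distinct.

The retractions $\psi_1$ and $\psi_2$ induce the same homomorphism
\begin{align*}
W\to G'\ast\langle\sigma_5\rangle,
\end{align*}
which therefore kills $J\subset N_1N_2$. The kernel of $G'\ast\langle\sigma_5\rangle\to G'$ is the free product of the groups of order two generated by $s_h=h\sigma_5h^{-1}$, for $h\in G'$. The images of $c_1$ and $c_2$ are $s_us_1$ and $s_{\sigma_1u}s_{\sigma_1}$. They involve four distinct free factors, so they generate a free group of rank two. Hence the image of $\widehat{u}$ is non-trivial, and $\widehat{u}\notin J$.
\end{proof}

\subsection{Undecidability}\label{subsec:final}
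\begin{proof}[Proof of Theorems~\ref{intro:equiv} and~\ref{intro:sod}]
Borisov~\cite{Bor} constructed a finitely presented group with twelve relators and unsolvable word problem. By~\cite{HNN} it embeds in a group $G$ with two generators and twelve relators, whose word problem is then also unsolvable. For $n\ge65$ we take $B_1,B_2$ from Proposition~\ref{prop:word}, and let $B_3,B_4,B_5$ be the identity matrix. We set
\begin{align*}
\Gamma:=\rho_2(\ker\rho_1)\subset\PGL_n(\bQ).
\end{align*}
By Proposition~\ref{prop:word}, membership in $\Gamma$ is undecidable.

Let $\Sigma\subset\bP^{n-1}(\bQ)$ be a finite set with trivial stabilizer in $\PGL_n(\bC)$. For example, take $n+2$ general rational points on a rational normal curve. They determine the curve, and have trivial stabilizer in $\PGL_2$. For $\gamma\in\PGL_n$, let $S(\gamma)$ be the union of $\Sigma\subset\Pi_1$ and $\gamma\Sigma\subset\Pi_2$. The varieties $Y_{\gamma}:=Y_{S(\gamma)}$ are the fibers of the blow-up of $\Bl_PX\times\PGL_n$ along disjoint sections. So they form a smooth projective family defined over $\bQ$. For $w\in W$ we have
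\begin{align*}
wS(\gamma)\subset S(\gamma')\iff wS(\gamma)=S(\gamma')\iff\rho_1(w)=1\mbox{ and }\rho_2(w)\gamma=\gamma'.
\end{align*}
Such a $w$ exists if and only if $\gamma'\in\Gamma\gamma$.

For Theorem~\ref{intro:equiv}, take $X$ as in (I) with $n=65$ and $N=m-64$. Then $Y_{\gamma}$ is obtained from a projective bundle over $(\bP^1)^n$ by blowing up points. So it is rational, and it has a full exceptional collection by~\cite{Orl}. The other assertions follow from Proposition~\ref{prop:equiv}.

For Theorem~\ref{intro:sod}, take $X$ as in (II). It has Kodaira dimension one, and we apply Propositions~\ref{prop:equiv} and~\ref{prop:ff}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zfc}]
We use the family of Theorem~\ref{intro:equiv}. If $\gamma\in\Gamma$, then a search through $W$ finds a witness, and ZFC proves that $D^b(Y_1)\simeq D^b(Y_{\gamma})$. Suppose that ZFC proved the negation for every rational $\gamma\notin\Gamma$. By consistency, a search through all proofs would then decide membership in $\Gamma$, which is impossible.
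\end{proof}

\subsection{Tilting bundles}\label{subsec:tilt}
The following lemma uses universal extensions as in Hille--Perling~\cite{HP}. See~\cite{Tilt} for blow-ups along more general centers. We include the short proof.

\begin{lem}\label{lem:tilt}
Let $Z$ be a smooth projective variety of dimension $m\ge2$ over a field, with a tilting bundle $T$. Then the blow-up $b\colon\widetilde{Z}\to Z$ at a rational point has a tilting bundle.
\end{lem}
\begin{proof}
Let $\mathfrak{m}$ be the ideal of the point and $E$ the exceptional divisor. Set $R_j=\oO(jE)/\oO$ for $1\le j\le m-1$. The sheaves $R_j$ and $b^{\ast}T$ generate $D^b(\widetilde{Z})$ by~\cite{Orl}. We have $\dR b_{\ast}\oO(jE)=\mathfrak{m}^{\max(-j,0)}$ for all $j\le m-1$. This gives
\begin{align*}
&\dR\Hom(b^{\ast}T,R_j)=0,\qquad\dR\Hom(R_i,R_j)=\mathfrak{m}^{\max(i-j,0)}/\mathfrak{m}^i,\\
&\dR\Hom(R_j,b^{\ast}T)=(T/\mathfrak{m}^jT)[-1].
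\end{align*}
A basis of $\Ext^1(R_j,b^{\ast}T)$ defines an extension
\begin{align*}
0\to b^{\ast}T^{\oplus l_j}\to V_j\to R_j\to0
\end{align*}
with $\Ext^{>0}(V_j,b^{\ast}T)=0$. The above formulas then show that the generator $b^{\ast}T\oplus\bigoplus_jV_j$ has no higher self-extensions.

After trivializing $T$ near the point, the class of the extension is a vector over $\oO/\mathfrak{m}^j$ with an invertible entry. A local change of basis makes it $(1,0,\ldots,0)$. So near $E$, the sheaf $V_j$ is the direct sum of $\oO(jE)$ and a trivial bundle. In particular it is locally free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:findim}]
We use the family of Theorem~\ref{intro:equiv}. Let $T_0$ be a tilting bundle on $(\bP^1)^n$. By the projective bundle formula and Serre vanishing,
\begin{align*}
\bigoplus_{j=0}^{N-1}T_0\otimes\oO_X\bigl(jH_0+jl(H_1+\cdots+H_n)\bigr)
\end{align*}
is a tilting bundle on $X$ for $l\gg0$. By Lemma~\ref{lem:tilt}, the fiber of the family over any point of the $\bQ$-scheme $\PGL_n$ has a tilting bundle over the residue field.

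We now spread out and use noetherian induction. This divides $\PGL_n$ into finitely many affine locally closed subschemes, over each of which there is a fiberwise tilting bundle whose endomorphism algebra is a free module. So for $\gamma\in\PGL_n(\bQ)$, we can compute the structure constants of a finite dimensional $\bQ$-algebra $A_{\gamma}$ with
\begin{align*}
D^b(Y_{\gamma})\simeq D^b(\mathrm{mod}\,A_{\gamma}\otimes\bC)
\end{align*}
by evaluating finitely many fixed regular functions. It has finite global dimension because $Y_{\gamma}$ is smooth. By Theorem~\ref{intro:equiv}, the algebras $A_1\otimes\bC$ and $A_{\gamma}\otimes\bC$ are derived equivalent if and only if $\gamma\in\Gamma$, and this is undecidable.
\end{proof}

\end{document}
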